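\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\setminus}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\pol}{\operatorname{pol}}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title[Unknotting of singular hypersurfaces]{Vanishing homology and unknotting of singular projective hypersurfaces}
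\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hypersurface $V\subset\bP^{n+1}$, $n\ge3$, of degree $d\ge30$, with isolated singularities of total Milnor number less than $(d/2)^{\lfloor n/2\rfloor+1}$, is determined up to ambient isotopy by $d$ and the topological types of its singular points. The exponent is optimal, and for nodal threefolds of degree $d\ge60$ the exact threshold is $(d-1)^2$. The main step is an unknotting theorem for hypersurfaces with $\pi_n(\bP^{n+1}\m V)=0$. In the corresponding range we also determine the integer homology and the vanishing homology of hypersurfaces with non-isolated singularities.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $V=\{f=0\}\subset\bP:=\bP^{n+1}$ be a reduced complex hypersurface of degree $d\ge2$, with singular locus $\Sigma$ and complement $U$. If $V$ is smooth, then $n$ and $d$ determine it up to ambient isotopy. If $V$ is singular, its topology may depend on the position of the singularities as well as on their local types. Two hypersurfaces with the same degree and local types but with different embedded topology form a \emph{Zariski pair}.

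For isolated singularities, Dimca \cite{Di0}, \cite{Di} expressed the integer homology of $V$ through a morphism of lattices. Siersma and Tib\u ar \cite{ST} introduced the \emph{vanishing homology} $H^\curlyvee_*(V)=H_*(\mathbb V_\Delta,V_\e;\bZ)$, where $\mathbb V_\Delta\simeq V$ is the total space of a general smoothing with smooth fibre $V_\e$, and studied it for $\dim\Sigma=1$. Maxim, P\u aunescu and Tib\u ar \cite{MPT} showed that in general it lies in degrees $n+1,\dots,n+1+\dim\Sigma$. To pass to $H_*(V)$ one needs the boundary map
\[ \Phi_n:H^\curlyvee_{n+1}(V)\to H_n(V_\e), \]
which records the position of the singularities. Its identification is the difficulty left open in \cite{ST}.

Over the rationals, it is known that extra homology in degree $n+1$ requires many singularities. Lindner \cite{Lin} proved a bound linear in $d$. Cheltsov \cite{Ch} found the sharp bound $(d-1)^2$ for nodal threefolds, and Kloosterman \cite{Kl} treated nodal hypersurfaces of higher dimension. See \cite{JS} for recent work on this defect.

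Less is known about the embedded topology. Libgober \cite{Li} showed that $\pi_n(U)$ depends on the position of the singular points. Uniqueness of the embedded type has been deduced from the connectedness of equisingular families, under conditions linear in $d$. One such condition is $d+1\ge\sum(s_r+1)$, where the $s_r$ are the determinacy orders \cite{Di}. As abstract spaces, nodal hypersurfaces of high degree were described by Netsvetaev \cite{Ne}, and certain threefolds with one singular point were classified by Su \cite{Su}.

We show that the position of the singularities has no topological effect up to a threshold of optimal order. We measure the size of the singularities as follows.

\begin{definition}
Let $\pol(V)$ be the degree of the gradient map $\nabla f:\bP\dashrightarrow\bP$. The \emph{polar defect} of $V$ is
\[ \delta(V):=(d-1)^{n+1}-\pol(V). \]
For isolated singularities it equals the total Milnor number $\mu(V)$, by \cite{DP}. Throughout the paper we put
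\[ N:=n+1,\qquad k:=\lfloor n/2\rfloor+1. \]
\end{definition}

Theorem \ref{t:hom} allows non-isolated singularities. It says that if $\delta(V)<(d/2)^k$, then the vanishing homology is concentrated in degree $n+1$ and $\Phi_n$ is split injective. The integer homology of $V$ is then determined by its Euler characteristic, and the Milnor fibre of $f$ is a bouquet of spheres.

Our main result is the unknotting Theorem \ref{t:unknot}. It concerns hypersurfaces of dimension $n\ge3$ with isolated singularities, and with $\mu(V)$ below an explicit bound of order $d^{n+1}$. It says that \emph{if $\pi_n(U)=0$, then the degree and the local topological types determine $V$ up to ambient isotopy.}

Together these give Theorem \ref{t:zariski}: for $n\ge3$ and $d\ge30$ there are no Zariski pairs with
\[ \mu(V)<(d/2)^{k}. \]
The exponent $k$ cannot be raised (Example \ref{ex:sharp}). For nodal threefolds of degree $d\ge60$, the first Zariski pair has exactly $(d-1)^2$ nodes (Theorem \ref{t:three}). Equisingular families can be reducible within our range (Example \ref{ex:red}), and the isotopies that we construct are topological.

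The proofs draw on several earlier ideas. In \S\ref{s:hom} we use the differentiation of sections, as in \cite{EKL}, and Lefschetz theory with a base locus, as in \cite{OS}, \cite{DGF}. The use of positivity to control the complement goes back to Nori \cite{No}. The geometric tools of \S\ref{s:pages} come from Levine's classification of simple knots \cite{Le} and its fibred version \cite{Du}, \cite{Ka}. Uniqueness theorems for smooth submanifolds of codimension two were proved by Freedman \cite{Fr}. In \S\ref{s:proof} we compare two summands through a third one disjoint from both, a standard cancellation device (see \cite{GRW}). Trivial sublattices of Seifert forms were used for plane curves by Rudolph \cite{Ru}.

\section{Vanishing homology in case of small polar defect}\label{s:hom}

Homology has integer coefficients unless stated otherwise. We write $V^\circ=V\m\Sigma$, and $F_f=\{f=1\}\subset\bC^{N+1}$ for the Milnor fibre, which is a $d$-fold cyclic cover of $U$. For $X\subset\bP$, let $\hat X$ be its preimage in $\bC^{N+1}\m\{0\}$.

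\begin{theorem}\label{t:hom}
Let $n\ge2$ and $\delta(V)<(d/2)^k$. Then:
\begin{enumerate}
\item The pair $(\bP,V^\circ)$ is $n$-connected.
\item $H_j(V)\simeq H_j(\bP^n)$ for $j\ne n$, and $H^\curlyvee_j(V)=0$ for $j\neq n+1$. Moreover
\[ 0\to H^\curlyvee_{n+1}(V)\xrightarrow{\Phi_n}H_n(V_\e)\to H_n(V)\to0 \]
is an exact sequence of free abelian groups.
\item $F_f$ is homotopy equivalent to a bouquet of $(n+1)$-spheres. In particular $\pi_1(U)=\bZ/d$, and $\pi_j(U)=0$ for $2\le j\le n$.
\end{enumerate}
\end{theorem}

\subsection{The base locus}
Let $J\subset\bC[x_0,\dots,x_N]$ be the Jacobian ideal of $f$, and let $I_t$ be the saturation of $J^t$. We have $I_sI_t\subset I_{s+t}$, and partial derivatives map $I_t$ into $I_{t-1}$. Let $\cB\subset\bP$ be the common zero set of all forms
\[ g\in I_t\quad\text{with}\quad t\ge1,\quad \deg g<td/2. \]
It contains $\Sigma$.

\begin{proposition}\label{p:base}
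If $\dim\cB\ge j\ge1$, then $\delta(V)\ge(d/2)^j$.
\end{proposition}

\begin{proof}
Put $a=d/2$, so that $1\le a\le d-1$, and fix $t$. Take general linear coordinates $x_0,y_1,\dots,y_{N-j},z_1,\dots,z_j$. Then $x_0$ is not a zero divisor modulo $I_t$, and no non-zero form in $z$ alone vanishes on $\cB\cap\{x_0=0\}$. Let $Q$ be spanned by the monomials $x_0^cy^\alpha z^\beta$ of degree $t(d-1)$ with $a|\alpha|+|\beta|<at$. Every pair $(\alpha,\beta)$ satisfying this inequality occurs, so
\[ \dim Q=a^jt^N/N!+O(t^{N-1}). \]

We claim that $Q\cap I_t=0$. Otherwise divide a non-zero element by the highest possible power of $x_0$, obtaining $g\in I_t$. Choose a monomial $y^\alpha z^\beta$ of $g|_{x_0=0}$ with $r=|\alpha|$ maximal. Then $r<t$, and $\partial_y^\alpha g\in I_{t-r}$ has degree $|\beta|<a(t-r)$. Hence it vanishes on $\cB$. But by the maximality of $r$, its restriction to $x_0=0$ is a non-zero form in $z$ alone. This contradiction proves the claim.

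On the blow-up of the Jacobian ideal sheaf, the partials of $f$ generate a line bundle $\mathcal L$ with $\mathcal L^N=\pol(V)$. For large $t$ the sections of $\mathcal L^t$ are the forms of degree $t(d-1)$ in $I_t$, and they make up a space of dimension $\pol(V)t^N/N!+O(t^{N-1})$; see \cite[5.4.24 and 1.4.41]{La}. Its codimension is therefore $\delta(V)t^N/N!+O(t^{N-1})$. Now compare with $\dim Q$ and let $t\to\infty$.
\end{proof}

\subsection{A neighbourhood of the smooth part}
For $c>0$, consider the open set
\[ \Omega=\{[x]\in\bP\ \mid\ |f(x)|\,|x|^{d-2}<c\,|\nabla f(x)|^2\}. \]
It contains $V^\circ$ and does not meet $\Sigma$.

\begin{lemma}\label{l:newton}
For small $c$ there is a smooth map $\Psi(x,w)$, defined for $x\in\hat\Omega$ and $|w|\le|f(x)|$, with values in $\{\nabla f\ne0\}$, such that
\[ f(\Psi(x,w))=w,\quad \Psi(x,f(x))=x,\quad \Psi(\lambda x,\lambda^dw)=\lambda\Psi(x,w). \]
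In particular $\psi[x]=[\Psi(x,0)]$ is a retraction $\Omega\to V^\circ$, homotopic in $\bP$ to the inclusion of $\Omega$.
\end{lemma}

\begin{proof}
Consider the differential equation
\[ \dot y=(w-f(x))\,\overline{\nabla f(y)}/|\nabla f(y)|^2,\qquad y(0)=x. \]
It is compatible with scaling, and $f(y(s))=f(x)+s(w-f(x))$. Let $|x|=1$. As long as $|\nabla f(y)|\ge|\nabla f(x)|/2$, the speed is at most $4c|\nabla f(x)|$. The first and second derivatives of $f$ are bounded on $|y|\le2$. So for small $c$, independent of $x$, the solution stays in $|y|<2$ up to time $1$, and $\nabla f(y)$ changes by less than $|\nabla f(x)|/2$. Put $\Psi(x,w)=y(1)$.
\end{proof}

We use the following Lefschetz theorem \cite[Part II, \S1.2]{GM}. Let $X$ be a smooth connected variety and $\varphi:X\to\bP^m$ a morphism with finite fibres. If $X'$ is the preimage of the $\eta$-neighbourhood of a hyperplane, with $\eta$ small enough, then $(X,X')$ is $(\dim X-1)$-connected. The same holds if $X'$ is the preimage of a general hyperplane.

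\begin{lemma}\label{l:tube}
If $\cB\ne\bP$, there is an open set $\cT$ with $V\m\cB\subset\cT\subset\Omega\m\cB$ such that the pairs $(\bP\m\cB,\cT)$ and $(U\m\cB,\cT\m V)$ are $n$-connected.
\end{lemma}

\begin{proof}
Finitely many of the forms defining $\cB$ cut it out. After taking powers, they lie in one ideal $I_{2t}$ and have degrees less than $td$. Multiply each of them by all monomials of the complementary degree, to obtain a list $G=(G_1,\dots,G_m)$ of forms of degree $td$. The morphism $[f^t:G]:\bP\m\cB\to\bP^m$ is injective. The Lefschetz theorem, applied to $\bP\m\cB$ and to $U\m\cB$, gives the connectivity for $\cT=\{|f|^t<\eta|G|\}$ and small $\eta$. Since $G_i\in I_{2t}$, we have $|G|\le C|\nabla f|^{2t}$ on the unit sphere. Hence $\cT\subset\Omega$ for small $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{t:hom}}\label{ss:proofhom}
By Proposition \ref{p:base} we have $\dim\cB\le k-1\le n/2$. We use only this inequality.

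\smallskip
(a) By general position, $(\bP,\bP\m\cB)$ is $n$-connected and $(V^\circ,V\m\cB)$ is $(n-1)$-connected. Thus $(\bP,\cT)$ is $n$-connected. Consider
\begin{equation}\label{eq:chain}
V\m\cB\hookrightarrow\cT\xrightarrow{\ \psi\ }V^\circ\hookrightarrow\bP.
\end{equation}
The composite of the first two maps is onto on $\pi_j$ for $j<n$. The composite of the last two is bijective on $\pi_j$ for $j<n$, and onto for $j=n$. Hence $\psi$ is bijective on $\pi_j$ for $j<n$, and (a) follows.

\smallskip
The rest of the proof uses only (a), $\dim\Sigma\le n/2$ and $\dim\cB\le N/2$.

\smallskip
(b) Let $j>n$, and take coefficients in $\bZ$ or $\bZ/p$. Since $H_j(\Sigma)=0$, duality and (a) give
\[ H_j(V)\hookrightarrow H_j(V,\Sigma)\simeq H^{2n-j}(V^\circ)\simeq H^{2n-j}(\bP). \]
So $H_j(V)$ vanishes for odd $j$. For even $j\le2n$ it is free of rank one, generated by a linear section of $V$. Therefore $H_j(V_\e)\to H_j(V)$ is an isomorphism. It also follows that $H_{n+1}(V;\bZ)\to H_{n+1}(V;\bZ/p)$ is onto for every prime $p$, so $H_n(V;\bZ)$ is free. Finally $H_j^\curlyvee(V)=0$ for $j\le n$, by \cite{MPT}. The exact sequence of $(\mathbb V_\Delta,V_\e)$ now gives (b).

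\smallskip
(c) By (a), the manifold $\hat V^\circ$ is $(n-1)$-connected. It is a closed hypersurface of the $n$-connected manifold $\{\nabla f\ne0\}$, with complement $\hat U$. The Gysin sequence gives $H_j(\hat U)=0$ for $2\le j\le n$. Moreover $\pi_1(\hat U)$ is normally generated by one meridian.

The pair $(U,U\m\cB)$ is $n$-connected, hence so is $(U,\cT\m V)$, and so are its preimages in $\hat U$ and in $F_f$. For $x$ lying over $\cT\m V$, the loops $s\mapsto\Psi(x,e^{is}f(x))$ are meridians based at $x$ and depend continuously on $x$. A meridian is therefore central in $\pi_1(\hat U)$. Thus $\pi_1(\hat U)=\bZ$, and $F_f$ is simply connected.

On the part of $F_f$ over $\cT\m V$, the maps
\[ x\mapsto e^{is/d}\,\Psi(x,e^{-is})\in F_f,\qquad 0\le s\le2\pi, \]
join the inclusion to the monodromy $x\mapsto e^{2\pi i/d}x$. So the monodromy acts trivially on $H_j(F_f)$ for $j\le n$. The Wang sequence then embeds $H_j(F_f)$ in $H_j(\hat U)=0$ for $2\le j\le n$. Since $F_f$ is a Stein manifold of dimension $n+1$, this proves (c). \qed

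\section{Local theory of Seifert surfaces}\label{s:pages}

In \S\S\ref{s:pages}--\ref{s:types} we assume $n\ge3$. Let $S$ be an oriented standard sphere of dimension $2n+1$. A \emph{page} is an oriented smooth submanifold $G\subset S$ obtained from a $2n$-disc by attaching $n$-handles. Its boundary is $(n-2)$-connected. Closed Milnor fibres of isolated singularities are pages \cite[Theorem 6.6]{Mi}. All diffeomorphisms between spheres will preserve the orientations of the spheres and of the pages involved.

The lattice $H_n(G)$ carries the Seifert form $L(x,y)=\lk(x,y^+)$. With $\sigma=(-1)^{n+1}$ one has $\lk(x,y^-)=\sigma L(y,x)$, and the intersection form is $\pm(L(x,y)-\sigma L(y,x))$. We call $x$ and $y$ \emph{orthogonal} if $L(x,y)=L(y,x)=0$. A unimodular form has a \emph{monodromy} $h$, defined by
\begin{equation}\label{eq:mon}
L(x,y)=\sigma L(y,hx).
\end{equation}
Let $\bH^g$ be the lattice with basis $e_1,\dots,e_g,f_1,\dots,f_g$, where $L(e_i,f_i)=1$ and all other values on pairs of basis vectors are zero. Its isometry class does not change under transposition or change of sign. Its intersection form is unimodular, so every copy of $\bH^g$ in a Seifert lattice is a direct summand.

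We write $G\prec G'$ if $G\subset\Int G'$, with the same orientation, and $H_n(G)\to H_n(G')$ is split injective. The notation $G\preceq G'$ also allows equality. The next lemma is a relative form of results of Levine \cite{Le}, Durfee \cite{Du} and Kato \cite{Ka}.

\begin{lemma}\label{l:pages}
\begin{enumerate}
\item If $G\prec G'$, every direct summand of $H_n(G')$ containing $H_n(G)$ is the lattice of a page $G''$ with $G\prec G''\prec G'$.
\item Let $G\prec G_1$ and $G\prec G_2$. Every isometry $H_n(G_1)\to H_n(G_2)$ which is the identity on $H_n(G)$ is induced by an ambient isotopy of $S$ which fixes $G$ and carries $G_1$ to $G_2$. In particular, pages with isometric lattices are isotopic.
\item If $H_n(G)$ is unimodular, there is a diffeomorphism of $(S,G)$ which induces the monodromy and is isotopic in $S$ to the identity relative to $\partial G$.
\end{enumerate}
\end{lemma}

\begin{proof}
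(a) The cobordism $G'\m\Int G$ has dimension at least $6$. It is simply connected, as are its ends. Its homology relative to $\partial G$ is free and concentrated in degree $n$. By \cite{Sm} it consists of a collar and $n$-handles, and handle slides realize any basis of $H_n(G',G)$. Keep the appropriate handles.

(b) By (a) and induction, we may assume that each $G_i$ is obtained by attaching one handle to the same collar enlargement of $G$. We denote this enlargement again by $G$.

Let $E$ be the boundary of the $0$-handle of $G$ with the feet of the other handles removed. It is $(n-2)$-connected, of dimension $2n-1$. After handle slides, the two new handles are attached in $E$, and their cores, coned off in the $0$-handle, represent corresponding classes $v_1,v_2$. The classes of the attaching spheres in $\pi_{n-1}(E)=H_{n-1}(E)$ are given by the intersection numbers of $v_i$ with $H_n(G)$, so they agree. For $q\ge2$, homotopic embeddings of a $q$-sphere, or of a $q$-disc relative to its boundary, in a simply connected $(2q+1)$-manifold are isotopic \cite{Ha}. Using the collar, we can thus make the attaching spheres coincide.

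The space $S\m G$ is $(n-1)$-connected, and its $n$th homology is detected by linking with $H_n(G)$. Since $v_1$ and $v_2$ have the same Seifert pairings with $H_n(G)$, the cores are homotopic in the exterior of $G$ relative to their boundary. We can therefore make the cores coincide too. The positive normal fields along the core then differ by an element of $\pi_n(S^n)$, equal to $\pm(L(v_1,v_1)-L(v_2,v_2))=0$. Uniqueness of tubular neighbourhoods finishes the proof. For the last assertion, take a disc for $G$.

(c) Cutting $S$ along $G$ gives a simply connected relative cobordism from $G$ to $G$. By Alexander duality and unimodularity it is an $h$-cobordism, hence a product \cite{Sm}. So $G$ is a page of an open book, and one full turn in the appropriate direction is the required isotopy.
\end{proof}

\begin{lemma}\label{l:trivial}
If $H_n(G)\simeq\bH^g$, every diffeomorphism of $(S,G)$ is isotopic to the identity through homeomorphisms of $(S,\partial G)$.
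\end{lemma}

\begin{proof}
The standardly embedded connected sum of $g$ copies of $S^n\times S^n$, with an open disc removed, is a page with lattice $\bH^g$. By Lemma \ref{l:pages}(b), $\partial G$ is thus an unknotted sphere. After a smooth isotopy of $(S,\partial G)$, the diffeomorphism is the identity on a small ball centred on $\partial G$. The complement of this ball is a standard pair of balls, and Alexander's trick applies to it.
\end{proof}

\section{The Seifert model of the projective hypersurface}\label{s:model}

Two hypersurfaces with isolated singularities have \emph{the same local types} if there is a bijection between their singular points under which the local Seifert lattices are isometric. By Lemma \ref{l:pages}(b), this means that the oriented Milnor open books are isotopic. This section prepares the proof of the following theorem. Put
\[ g(n,d):=\lfloor d/4\rfloor\,\lfloor d/3\rfloor^3\,\lfloor d/2\rfloor^{n-3}. \]

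\begin{theorem}\label{t:unknot}
Let $V,V'\subset\bP^{n+1}$, $n\ge3$, be hypersurfaces of degree $d$ with isolated singularities of the same local types, and let $17\mu(V)\le g(n,d)$. If
\[ \pi_n(\bP\m V)=\pi_n(\bP\m V')=0, \]
then some homeomorphism of $\bP$ isotopic to the identity carries $V$ onto $V'$.
\end{theorem}

The smooth case is classical, so we assume $\mu:=\mu(V)\ge1$.

\subsection{Notations}
Let $D$ be the unit ball of $\bC^N=\bP\m\{x_0=0\}$, and let $S=\partial D$. Let $V_{\rm F}\subset\bP$ be the cone $x_1^d+\dots+x_N^d=0$, and let
\[ F=\{x\in S\mid x_1^d+\dots+x_N^d\in[0,\infty)\} \]
be its Milnor page, with Seifert lattice $(\Lambda,L)$.

For $r\in\Sigma$, let $B_r$ be a Milnor ball, with Milnor page $F_r\subset\partial B_r$. Let $(B,K,G_0)$ be the boundary connected sum of the triples $(B_r,V\cap B_r,F_r)$, formed at points of the links. Then $G_0$ is a page in $\partial B$. Its Seifert lattice $(\Lambda_0,A)$ is the orthogonal sum of the local lattices, so it is unimodular of rank $\mu$. From now on $h$ denotes its monodromy.

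The links are connected. By Lemma \ref{l:pages}(b) and the local conic structure, the local types therefore determine $(B,K,G_0)$ up to a homeomorphism which is a diffeomorphism near $\partial B$. We use the same triple for $V$ and $V'$.

For $G\prec G'$, choose a smooth function $u:G'\m\Int G\to[0,1]$ with regular levels $u^{-1}(0)=\partial G$ and $u^{-1}(1)=\partial G'$. Let $C(G,G')$ be the pair formed by $S\times[0,1]$ and the graph of $u$. The choices of $u$ form a convex set, so this pair is well defined relative to its two ends. Stacking $C(G,G')$ and $C(G',G'')$ gives $C(G,G'')$. We let $C(G,G)=(S,\partial G)\times[0,1]$.

\begin{definition}
A \emph{position} is a diffeomorphism $\theta:\partial B\to S$ with $\theta(G_0)\prec F$. It induces an isometric embedding $\iota_\theta:\Lambda_0\to\Lambda$, and it defines a pair
\[ X(\theta)=(B,K)\cup_\theta C(\theta(G_0),F) \]
with boundary $(S,\partial F)$. We write $\cong$ for a homeomorphism of such pairs which is the identity on $S$. Two positions are \emph{equivalent} if $X(\theta)\cong X(\theta')$.
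\end{definition}

\subsection{The position of $V$}

\begin{proposition}\label{p:model}
A smooth isotopy of $\bP$ carries $V$ to a set $V_1$ which coincides with $V_{\rm F}$ outside $\Int D$ and satisfies $(D,V_1\cap D)\cong X(\theta)$ for some position $\theta$. Moreover $D\m V_1$ is homotopy equivalent to $U\m H$, for a general hyperplane $H$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Take $H=\{x_0=0\}$. Multiply $f$ by a constant so that $f(1,x)$ has no positive real critical value. For small $s>0$, the polynomial $p(x)=f(s,x)$ defines a hypersurface projectively equivalent to $V$, which we again call $V$. It is close to the form $f(0,x)$, which has an isolated singularity. So $\Sigma\subset\Int D$, and $V$ is transversal to all spheres of radius at least $1$. This gives $D\m V\simeq U\m H$.

Let $s$ decrease to $0$, and then join $f(0,x)$ to the Fermat form through forms with isolated singularities. The hypersurface outside $\Int D$ and the page $\{p\ge0\}\cap S$ vary smoothly. By isotopy extension, they are carried to $V_{\rm F}\m\Int D$ and $F$ by an isotopy preserving $D$. We may therefore write $F=\{p\ge0\}\cap S$ in the rest of the proof.

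\emph{Step 2.} Let $Y=\{x\in D\mid p(x)\in[0,\infty)\}$, so that $F_r=Y\cap\partial B_r$. Join the balls $B_r$ by thin tubes around disjoint arcs in $V\cap\Int D$, and round the corners. This realizes $B$ inside $D$, with $K=V\cap B$ and $G_0=Y\cap\partial B$. Put
\[ D_0=D\m\Int B,\qquad Y_0=Y\cap D_0,\qquad M=V\cap D_0. \]
Then $Y_0$ is a manifold with corners, with faces $G_0$, $M$ and $F$.

There is a vector field $\xi$ on $Y_0$ with $dp(\xi)>0$ which points out of $B$ along $G_0$ and out of $D$ along $F$. These conditions are convex, so it suffices to meet them locally. Away from $G_0\cup F$, use that $p$ has no critical points on $Y_0$. On the boundaries of $G_0$ and $F$, use transversality. Elsewhere on $F_r$, use \cite[Lemma 5.9]{Mi}. On a tube $|v|^2+|p|^2\le\eta^2$, with coordinates $(t,v,p)$ and $t$ running along the arc, use $\partial/\partial\operatorname{Re}p$, adding a multiple of $\partial/\partial t$ at the ends. Along $F$, the Euler field works for $f(0,x)$ off the boundary, and the conditions persist for small $s$ by compactness.

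Since $p$ increases at a rate bounded below, every trajectory of $\xi$ runs from $G_0\cup M$ to $F$.

\emph{Step 3.} Extend $\xi$ to a neighbourhood of $Y_0\cup\partial D_0$ in $D_0$, transversally to $\partial D_0$. The trajectories starting in a thin regular neighbourhood $T_0\subset\partial B$ of $G_0$ sweep out a product $T=T_0\times[0,1]$ ending in $S$. The closure of $D_0\m T$ is a cobordism with product sides. It and its ends are simply connected, because $T$ has a spine of codimension $n+1$. Its homology relative to the inner end is $H_*(D_0,\partial B\cup T)=0$.

By the $h$-cobordism theorem, we can extend $\xi$ from $T$ and a collar of $S$ to a field whose trajectories identify $D_0$ with $S\times[0,1]$. Let $\theta:\partial B\to S$ be the resulting diffeomorphism. Then $\theta(G_0)\subset\Int F$. The induced map $\Lambda_0\to\Lambda$ preserves Seifert forms, and it is split injective since $A$ is unimodular. So $\theta$ is a position.

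Finally, push $M$ forward along the original field in $Y_0$, keeping its boundary fixed, until it lies in the union of $T$ and the collar of $S$. There the two fields agree, so $M$ has become the graph of a function $u$ on $F\m\Int\theta(G_0)$ of the required kind. Isotopy extension gives $(D,V\cap D)\cong X(\theta)$.
\end{proof}

\subsection{Changing the position}

\begin{lemma}\label{l:move}
Let $\theta(G_0)\preceq G\preceq F$. Let $\rho$ be a diffeomorphism of $(S,G)$ which is isotopic to the identity through homeomorphisms of $(S,\partial G)$. Then $\rho\theta$ is equivalent to $\theta$.
\end{lemma}

\begin{proof}
Write $X(\theta)=\big((B,K)\cup_\theta C(\theta(G_0),G)\big)\cup C(G,F)$, and similarly for $\rho\theta$. The identity of $B$ and $\rho\times\mathrm{id}$ give a homeomorphism between the first pieces, equal to $\rho$ on their boundary $(S,\partial G)$. The isotopy lets us correct it in a collar to be the identity there. Extend it by the identity of $C(G,F)$.
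\end{proof}

\subsection{The group $\pi_n(U)$}
For an isometric embedding $\iota:\Lambda_0\to\Lambda$, put
\[ \iota^\perp=\{v\in\Lambda\mid L(v,\iota\Lambda_0)=0\}. \]
As $A$ is unimodular, $\Lambda=\iota\Lambda_0\oplus\iota^\perp$. Define $b_\iota:\iota^\perp\to\Lambda_0$ by
\[ L(\iota z,v)=A(z,b_\iota v)\qquad(z\in\Lambda_0), \]
and let $R(\iota)\subset\Lambda_0$ be its image.

\begin{proposition}\label{p:alex}
If $\theta$ is the position of Proposition \ref{p:model} and $\iota=\iota_\theta$, then
\[ \pi_n(U)\simeq\Lambda_0\Big/\sum_{i\in\bZ}h^iR(\iota). \]
\end{proposition}

\begin{proof}
The Milnor fibre $F_f$ is $(n-1)$-connected \cite{KM}, so $\pi_n(U)=H_n(F_f)$. This is the $n$th homology of the infinite cyclic cover of $\hat U$. The space $U\m H$ is the general hyperplane section $\{x_0=1\}$ of $\hat U$, so the pair $(\hat U,U\m H)$ is $(n+1)$-connected. We may thus use the infinite cyclic cover of $U\m H$ instead. The inclusion $\partial B\m K\subset B\m K$ is a homotopy equivalence. Hence $U\m H$ is homotopy equivalent to the complement of the graph of $u$ in $S\times[0,1]$.

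Extend $u$ by zero on $\theta(G_0)$, and cut this complement along the hypersurface $\{(x,s)\mid x\in F,\ s\ge u(x)\}\simeq F$. What remains retracts downwards to $S\m\theta(G_0)$, whose $n$th homology is $\operatorname{Hom}(\Lambda_0,\bZ)$. By the Mayer--Vietoris sequence, $\pi_n(U)$ is the cokernel of
\[ \Lambda[t^{\pm1}]\to\operatorname{Hom}(\Lambda_0,\bZ)[t^{\pm1}],\qquad v\mapsto t\,L(\iota\,\cdot\,,v)-\sigma L(v,\iota\,\cdot\,). \]
Identify $y\in\Lambda_0$ with $A(\cdot,y)$. By \eqref{eq:mon}, this map sends $\iota y$ to $ty-hy$. It sends $v\in\iota^\perp$ to $t\,b_\iota v$. The formula follows.
\end{proof}

\section{Uniqueness of the position. Proof of Theorem \ref{t:unknot}}\label{s:proof}

\subsection{The Fermat lattice}
Write $g=g(n,d)$.

\begin{lemma}\label{l:room}
The lattice $\Lambda$ contains a copy of $\bH^g$.
\end{lemma}

\begin{proof}
By the Thom--Sebastiani formula for Seifert forms \cite{Sa}, $\Lambda$ has a basis $a_I$, $I\in\{0,\dots,d-2\}^N$, with the following values, up to transposition and a global sign:
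\[ L(a_I,a_J)=(-1)^{|J-I|}\ \text{ if }J-I\in\{0,1\}^N,\qquad L(a_I,a_J)=0\ \text{ otherwise}. \]
Here $|J-I|$ is the sum of the entries. Let $\epsilon_i$ be the unit vectors of $\bZ^N$, and put
\[ v=2a_0+a_{\epsilon_1}+a_{\epsilon_2}+a_{\epsilon_3}+a_{\epsilon_4},\qquad w=a_{2\epsilon_1}. \]
Then $L(v,v)=0$, $L(v,w)=-1$, $L(w,v)=0$ and $L(w,w)=1$. So $-v$ and $v+w$ span a copy of $\bH^1$. Translating the indices by elements of $4\bZ\times(3\bZ)^3\times(2\bZ)^{N-4}$ gives mutually orthogonal copies, and $g$ of them fit in the index set.
\end{proof}

\begin{lemma}\label{l:adjust}
Let $x_1,\dots,x_m\in\Lambda$.
\begin{enumerate}
\item If $g\ge4m$, some copy of $\bH^{g-4m}$ is orthogonal to all $x_i$.
\item Let $v_1,\dots,v_r\in\Lambda$ and $g\ge4m+5r$. By adding to each $v_j$ a vector orthogonal to all $x_i$, one can give $(L(v_j,v_l))$ any prescribed integer entries.
\end{enumerate}
\end{lemma}

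\begin{proof}
(a) Consider the $2m$ functionals $L(x_i,\cdot)$ and $L(\cdot,x_i)$ on $\bH^g$. Change the basis $e_j$, and dually the basis $f_j$, so that they vanish on $e_1,\dots,e_{g-2m}$. Then change $f_1,\dots,f_{g-2m}$ among themselves, and dually $e_1,\dots,e_{g-2m}$, so that they also vanish on $f_1,\dots,f_{g-4m}$.

(b) By (a), some copy of $\bH^r$ is orthogonal to all $x_i$ and all $v_j$. Adding $e_j+\sum_ic_{ij}f_i$ to $v_j$ adds the matrix $(c_{jl})$ to $(L(v_j,v_l))$.
\end{proof}

\subsection{Surjectivity of $b_\iota$}

\begin{proposition}\label{p:surj}
Let $g\ge17\mu$. If $\sum_{i\in\bZ}h^iR(\iota_\theta)=\Lambda_0$, then $\theta$ is equivalent to a position $\theta_1$ with $R(\iota_{\theta_1})=\Lambda_0$.
\end{proposition}

\begin{proof}
Let $\iota=\iota_\theta$ and $\beta\in R(\iota)$. We construct an equivalent position whose embedding $\iota'$ satisfies
\begin{equation}\label{eq:grow}
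R(\iota')\supset R(\iota)+\bZ\,h^{-1}\beta.
\end{equation}
Choose $v,w_1,\dots,w_\mu\in\iota^\perp$ such that $b_\iota v=\beta$ and the $b_\iota w_j$ generate $R(\iota)$. Adding vectors orthogonal to $\iota\Lambda_0$ preserves these properties. Since $g\ge4\mu+5(\mu+1)$, Lemma \ref{l:adjust}(b) lets us assume that $L(v,v)=1$ and that $v$ is orthogonal to all $w_j$.

The lattice $\Lambda_1=\iota\Lambda_0\oplus\bZ v$ has a block triangular Seifert matrix with unimodular diagonal blocks. So it is unimodular, and a direct summand of $\Lambda$. Let $h_1$ be its monodromy, and put
\[ \iota'z=\iota z-A(z,\beta)\,v. \]
Then $L(\iota'z,v)=0$ and $L(\iota'z,\iota y)=A(z,y)$. Hence $L(\iota'z,x)=\sigma L(x,\iota hz)$ for all $x\in\Lambda_1$, which means that
\[ \iota'=h_1^{-1}\iota h. \]
By Lemma \ref{l:pages}(a), $\Lambda_1$ is the lattice of a page $G$ with $\theta(G_0)\prec G\prec F$. Apply Lemmas \ref{l:pages}(c) and \ref{l:move}, first to $\theta(G_0)$ and then to $G$. This gives an equivalent position with embedding $\iota'$.

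Since $w_j$ is orthogonal to $v$, it lies in $\iota'^\perp$, and $b_{\iota'}w_j=b_\iota w_j$. Now put $\gamma=\sigma h^{-1}\beta$, so that $A(\gamma,z)=A(z,\beta)$, and let $w=v+\iota'\gamma$. Then
\[ L(w,\iota'z)=-A(z,\beta)+A(\gamma,z)=0,\qquad L(\iota'z,w)=A(z,\gamma). \]
So $w\in\iota'^\perp$ and $b_{\iota'}w=\gamma$. This proves \eqref{eq:grow}.

An increasing chain of subgroups of $\Lambda_0$ terminates. After finitely many steps we thus reach a subgroup $R\supset R(\iota_\theta)$ with $h^{-1}R\subset R$. By the Cayley--Hamilton theorem, $h$ is an integer polynomial in $h^{-1}$. So $R$ contains every $h^iR(\iota_\theta)$, and $R=\Lambda_0$.
\end{proof}

\subsection{Comparison of two positions}
Let $\theta,\theta'$ be the positions of $V,V'$ given by Proposition \ref{p:model}, with embeddings $\iota,\iota'$. It suffices to prove that they are equivalent. Indeed, we then get a homeomorphism of $\bP$ supported in $D$ which carries $V_1$ onto $V_1'$, and it is isotopic to the identity by Alexander's trick. By Propositions \ref{p:alex} and \ref{p:surj}, we may assume that $R(\iota)=R(\iota')=\Lambda_0$.

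\subsubsection{Enclosing the singularities in a page with lattice $\bH^\mu$}
Fix a basis $z_1,\dots,z_\mu$ of $\Lambda_0$. Since $b_\iota$ is onto and $A$ is unimodular, there are $v_j\in\iota^\perp$ with $L(\iota z_i,v_j)=\delta_{ij}$. By Lemma \ref{l:adjust}(b) we may assume that $L(v_i,v_j)=0$ for all $i,j$. The vectors
\[ e_i=\iota z_i-\sum_jA(z_j,z_i)v_j,\qquad f_i=v_i \]
then span a copy of $\bH^\mu$ containing $\iota\Lambda_0$. By Lemma \ref{l:pages}(a), it is the lattice of a page $W$ with $\theta(G_0)\prec W\prec F$. Construct $W'$ from $\theta'$ in the same way.

The Seifert matrix in the basis $\iota z_i,v_j$ depends only on $A$. By Lemma \ref{l:pages}(b), an isotopy of $\partial B$ fixing $G_0$ therefore carries $\theta^{-1}(W)$ to $\theta'^{-1}(W')$. Using Lemma \ref{l:move} with $G=\theta'(G_0)$, we may assume that
\[ \theta^{-1}(W)=\theta'^{-1}(W')=:W_0. \]

\subsubsection{Moving both pages onto a third}
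The lattices of $W$ and $W'$ have $4\mu$ generators together, and $g-16\mu\ge\mu$. By Lemma \ref{l:adjust}(a), some copy of $\bH^\mu$ is orthogonal to both. It is the lattice of a page $W''\prec F$. We claim that $\theta$ is equivalent to a position which carries $W_0$ onto $W''$.

The pages $W$ and $W''$ are regular neighbourhoods in $F$ of bouquets of $n$-spheres. Put the two bouquets in general position. Each sphere of one has intersection number zero with each sphere of the other. As $F$ is simply connected and $n\ge3$, Whitney's trick removes the intersection points; the interiors of the Whitney discs miss both bouquets by general position. So an isotopy of $F$ supported in its interior moves $W$ off $W''$. Extend it to $S$ and apply Lemma \ref{l:move} with $G=F$. We may now assume that $W\cap W''=\emptyset$.

Join $W$ and $W''$ by a $1$-handle in $F$, and add a collar. This gives a page $G\prec F$ whose lattice is the orthogonal sum $H_n(W)\oplus H_n(W'')\simeq\bH^{2\mu}$. By Lemma \ref{l:pages}(b), a diffeomorphism of $S$ carries $W$ onto $W''$. A second application, relative to $W''$, carries the image of $G$ back onto $G$. We obtain a diffeomorphism $\rho$ of $(S,G)$ with $\rho(W)=W''$. By Lemmas \ref{l:trivial} and \ref{l:move}, $\rho\theta$ is equivalent to $\theta$. This proves the claim.

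The same argument applies to $\theta'$, with the same page $W''$. We may thus assume that $\theta(W_0)=\theta'(W_0)=W''$. Then $\theta'\theta^{-1}$ is a diffeomorphism of $(S,W'')$. By Lemmas \ref{l:trivial} and \ref{l:move} again, $\theta$ and $\theta'$ are equivalent. Theorem \ref{t:unknot} is proved. \qed

\section{Topological types of hypersurfaces with isolated singularities}\label{s:types}

\begin{theorem}\label{t:zariski}
Let $n\ge3$ and $d\ge30$. Two hypersurfaces of degree $d$ in $\bP^{n+1}$, with isolated singularities of the same local types and with $\mu<(d/2)^{k}$, are topologically ambient isotopic.
\end{theorem}

\begin{proof}
For $d\ge30$ we have $g(3,d)\ge(d-3)(d-2)^3/108\ge6d^2$. Hence
\[ g(n,d)\ge24(d/2)^2\lfloor d/2\rfloor^{n-3}\ge17(d/2)^k. \]
Now combine Theorems \ref{t:hom}(c) and \ref{t:unknot}.
\end{proof}

In odd dimensions, the rational defect is the only obstruction for one more power of $d$.

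\begin{proposition}\label{p:odd}
Let $n=2k-1\ge3$, and let $V$ have isolated singularities with $\mu(V)<(d/2)^{k+1}$. If $b_{n+1}(V)=1$, then the conclusions of Theorem \ref{t:hom} hold.
\end{proposition}

\begin{proof}
By Proposition \ref{p:base} we have $\dim\cB\le k=N/2$. By \S\ref{ss:proofhom} it is therefore enough to prove (a). The pair $(\bP,\cT)$ is still $n$-connected, and $(V^\circ,V\m\cB)$ is $(n-2)$-connected. The argument with \eqref{eq:chain} shows that $(\bP,V^\circ)$ is $(n-1)$-connected. Since $H_n(\bP)=0$, the Hurewicz theorem gives
\[ \pi_n(\bP,V^\circ)\simeq E:=\ker\big(H_{n-1}(V^\circ)\to H_{n-1}(\bP)\big). \]
The image of $H_{n-1}(V\m\cB)$ in $H_{n-1}(V^\circ)$ lies in $\psi_*H_{n-1}(\cT)$, which meets $E$ trivially. So $E$ embeds in
\[ H_{n-1}(V^\circ,V\m\cB)\simeq H^{2k}_c(\cB\cap V^\circ). \]
This group is free because $\dim\cB\le k$. By duality, the rank of $E$ is $b_{n+1}(V)-1=0$. Hence $E=0$.
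\end{proof}

\begin{theorem}\label{t:three}
Let $d\ge60$. Any two nodal threefolds of degree $d$ in $\bP^4$ with the same number $m<(d-1)^2$ of nodes are topologically ambient isotopic. This fails for $m=(d-1)^2$.
\end{theorem}

\begin{proof}
A nodal threefold with fewer than $(d-1)^2$ nodes has $b_4=1$, by \cite{Ch}; see also \cite{Kl}. For $d\ge60$ we have $(d-1)^2\le(d/2)^3$ and $17(d-1)^2\le g(3,d)$. So Proposition \ref{p:odd} and Theorem \ref{t:unknot} apply. The last assertion is shown in Example \ref{ex:sharp}.
\end{proof}

\begin{remark}
Kloosterman \cite{Kl} deduces from the Eisenbud--Green--Harris conjecture that a nodal hypersurface in $\bP^{2k}$ with $b_{2k}>1$ has at least $(d-1)^k$ nodes. A proof of that conjecture in characteristic zero is given in the preprint \cite{OA}. Granting it, the same argument shows that $(d-1)^k$ is the exact threshold for nodal hypersurfaces in $\bP^{2k}$, for all $k\ge2$ and large $d$. None of our theorems depends on this.
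\end{remark}

\section{Computations and examples}

\subsection{Hypersurfaces with 1-dimensional singular locus}
Put $e(V)=(-1)^{n+1}(\chi(V)-\chi(V_\e))$. For a general hyperplane $H$ one has $\pol(V)=(-1)^N\chi(U\m H)$, by \cite{DP}. This gives $\delta(V)=e(V)+e(V\cap H)$. If $\Sigma$ has dimension one, with curve components $\Sigma_i$ and transversal Milnor numbers $\mu_i^\pitchfork$, we obtain
\[ \delta(V)=e(V)+\sum_i\mu_i^\pitchfork\deg\Sigma_i. \]
The Euler characteristic formula in \cite[\S6]{ST} computes $e(V)$ from local data. It therefore suffices both to test the hypothesis of Theorem \ref{t:hom} and to find all the groups, since the theorem gives
\[ H^\curlyvee_{n+2}(V)=0,\qquad H^\curlyvee_{n+1}(V)\simeq\bZ^{e(V)},\qquad H_n(V)\simeq\bZ^{\,b_n(V_\e)-e(V)}. \]
No information on the vertical monodromies is needed.

\begin{example}
Let $\Sigma$ be a smooth connected curve of degree $m$ and genus $q$, with transversal type $A_1$ and only $D_\infty$ special points. These points are the zeros of the transversal Hessian, so there are $\gamma=ndm-2((n+2)m+2q-2)$ of them. The formula of \cite{ST} gives
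\[ e(V)=dm+2\gamma+2q-2=(2n+1)dm-4(n+2)m-6(q-1). \]
Thus $\delta(V)<(2n+1)dm$, and Theorem \ref{t:hom} applies whenever $(4n+2)m\le(d/2)^{k-1}$.
\end{example}

\subsection{Sharpness}

\begin{example}[nodes on a grid]\label{ex:grid}
Let $Z$ be any set of $m$ points of the grid $\{1,\dots,c\}^N\subset\bC^N$, where $c\ge2$. As a subscheme of $\bP$, it is cut out by the $N$ equations of the grid and the Lagrange polynomials of the omitted points. All of these have degree at most $N(c-1)$.

Let $d>2N(c-1)$. By Bertini's theorem, a general form of degree $d$ in the square of their ideal has nodes at $Z$ and no other singularities. Its base locus is $\cB=Z$. By \S\ref{ss:proofhom}, the conclusions of Theorem \ref{t:hom} hold for it. For $n\ge2$ and large $d$, this provides every number $m\le d^k$ of nodes. For $N=4$ and $d\ge60$ it provides $m=(d-1)^2$, with $c=\lceil\sqrt{d-1}\,\rceil$.
\end{example}

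\begin{example}[Zariski pairs]\label{ex:sharp}
Let the $g_i$ be general forms of degree $d-1$.

For $n=2k-1$, the hypersurface $\sum_{i=1}^kx_ig_i=0$ has exactly $(d-1)^k$ nodes. It contains a linear space of dimension $k$. So $H_{n+1}(V)$ is not generated by a linear section of $V$, which has degree $d$. By the proof of Theorem \ref{t:hom}(b), the pair $(\bP,V^\circ)$ is not $n$-connected.

For $n=2k-2$ and even $d$, let $q$ be a general form of degree $d/2$. The hypersurface $\sum_{i=1}^{k-1}x_ig_i+q^2=0$ has exactly $(d-1)^{k-1}d/2$ nodes. Its section by $x_1=\dots=x_{k-1}=0$ has multiplicity two. So the generator of $H^n(\bP)$ becomes divisible by $2$ on $V^\circ$, and again $(\bP,V^\circ)$ is not $n$-connected.

An ambient homeomorphism preserves the set of nodes, since these are the points where $V$ is not locally flat. So each of these hypersurfaces forms a Zariski pair with one from Example \ref{ex:grid}. The exponent $k$ in Theorems \ref{t:hom} and \ref{t:zariski} is therefore optimal. We do not claim that the constant $2^{-k}$ is.
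\end{example}

\begin{example}[a reducible equisingular family]\label{ex:red}
Let $d$ be large, and consider forms of degree $d$ on $\bP^7$ with exactly $m=(d-1)^3$ nodes. The nodes in Example \ref{ex:grid} impose independent conditions in degree $d$, so this family has a component of codimension $m$. The family also contains the general form of degree $d$ in the ideal $(x_1,x_2,x_3,x_4^2)$. The forms in this ideal have codimension $\binom{d+3}{3}+\binom{d+2}{3}<m$. Hence the family has components of different dimensions. Since $m<(d/2)^4$, all its members are nevertheless ambient isotopic, by Theorem \ref{t:zariski}. Related phenomena for plane curves are studied in \cite{RS}.
\end{example}

\end{document}
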